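# Global regularity for the spatially homogeneous Landau equation at and beyond the Fisher-critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spatially homogeneous Landau equation with kernel $|z|^{\gamma+2}\Pi(z)$ in dimension $d\ge3$. Its Fisher information is non-increasing, and this bound is scaling critical at $\gamma=-4$. We prove that smooth data of arbitrary size launch unique global smooth solutions whenever $-4-\varepsilon_d\le\gamma<-2$, where $\varepsilon_d>0$ depends only on the dimension. In particular, the Landau–Coulomb equation does not blow up in dimension four. The proof rests on a Morrey bound for the Fisher density, uniform in time, whose scaling is better than that of the Fisher information by a fixed power. We obtain it from a dyadic commutator estimate and from tracing a concentration backwards in time.

## 1. Introduction

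We study the equation
$$
\partial_tf=Q(f,f):=\nabla\cdot\int_{\mathbb R^d}K(v-v_*)\,(f_*\nabla f-f\,\nabla f_*)\,dv_*,\qquad v\in\mathbb R^d,\quad d\ge3, \tag{1.1}
$$
where $f=f(t,v)\ge0$, a star denotes evaluation at $v_*$, and
$$
K(z)=|z|^{\gamma+2}\,\Pi(z),\qquad \Pi(z)=\mathrm{Id}-\frac{z\otimes z}{|z|^2}.
$$
With $A[f]=K*f$ and $b[f]=\operatorname{div}A[f]$ we have
$$Q(f,f)=\nabla\cdot(A[f]\nabla f-b[f]f)=A[f]:\nabla^2f-f\operatorname{div}b[f].$$
The Coulomb case is $\gamma=-d$, in which the last term is a positive multiple of $f^2$. Throughout the paper
$$
\sigma:=-(\gamma+2)\in(0,2.1]. \tag{A}
$$

### 1.1. Preliminaries and main results

We write $X\lesssim Y$ if $X\le CY$. In Sections 2–5 the constants $c,C$ depend only on $d$. We set $\langle v\rangle=(1+|v|^2)^{1/2}$, $B_R=B(0,R)$ and $d_*=d/(d-2)$. The space $H^l_k$ consists of the functions whose derivatives of order at most $l$ lie in $L^2(\langle v\rangle^{2k}dv)$, and $H_k^\infty=\bigcap_lH^l_k$. We fix a smooth non-increasing function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

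For $f>0$ put
$$
\xi=\nabla\log f,\qquad G=\nabla^2\log f,\qquad dm=f\,dv,\qquad d\mu=f|\xi|^2\,dv .
$$
We write $m(w)=\int w\,dm$ and $\mu(w)=\int w\,d\mu$, with a subscript $t$ when the time matters. The Fisher information is $I(f)=\mu(\mathbb R^d)$. Mass and energy are conserved by (1.1).

**Definition 1.1.** A solution on $[0,T]$ is *admissible* if, for some $k\ge10d$ and $c_0>0$, it belongs to $C^1([0,T];H^\infty_k)$ and satisfies $f\ge c_0\langle v\rangle^{-k-d}$.

For such solutions $|\nabla^i\log f|\le C_{f,i}\langle v\rangle^{id}$. Hence all integrals below converge and all integrations by parts are legitimate. No estimate will depend on $c_0$.

**Theorem 1.2 (Global regularity).** *For every $d\ge3$ there is $\varepsilon_d>0$ with the following property. Let*
$$-4-\varepsilon_d\le\gamma<-2$$
*and let $f_0\ge0$ be a Schwartz function. Then (1.1) has a unique non-negative solution $f\in C^1([0,\infty);\mathcal S(\mathbb R^d))$ with $f(0)=f_0$.*

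**Corollary 1.3.** *The Landau–Coulomb equation in $\mathbb R^4$ has a unique global smooth solution for every non-negative Schwartz datum.*

The theorem is a consequence of the following scale-invariant estimate.

**Theorem 1.4 (Morrey estimate).** *For every $d\ge3$ there are $\eta\in(0,10^{-3}]$ and $C>0$, depending only on $d$, such that for $-4-\eta^2\le\gamma\le-4$ every admissible solution satisfies*
$$
\sup_{0\le t\le T}\ \sup_{x\in\mathbb R^d,\ \rho>0}\ \frac1{\rho^{\eta}}\int_{B(x,\rho)}\frac{|\nabla f(t)|^2}{f(t)}\,dv\ \le\ C\int_{\mathbb R^d}f_0\,|\nabla\log f_0|^{2+\eta}\,dv . \tag{1.2}
$$

**Remark 1.5.** One can take $\varepsilon_d=\eta^2$. This number is small and we do not compute it, but it is independent of the datum. We do not reach the whole range $\gamma>-d-2$, nor the Coulomb case in dimension $d\ge5$.

### 1.2. Previous related work

Villani [Vil98] constructed global weak solutions for very soft potentials. Desvillettes [Des15] studied them for $\gamma>-4$ and pointed out that the limiting value $-4$ is the same in all dimensions. Global regularity for $\gamma\ge-2$ is classical; see [Wu14, Sil17]. For $\gamma<-2$ it remained open for a long time [Sil22], and the available results were conditional or assumed symmetry; see for instance [GG16, Sil17, ABDL23].

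Guillen and Silvestre [GS25] proved that the Fisher information decreases, and deduced global regularity for $d=3$ and $\gamma\ge-3$. Ji [Ji24a] improved the underlying inequality on the sphere and obtained it in all dimensions. In $\mathbb R^3$ the monotonicity is therefore known for $|\gamma|\le\sqrt{22}$. The Boltzmann equation was treated by Imbert, Silvestre and Villani [ISV26], with global regularity when $\gamma+2s>-2$; see also [Vil25]. For the Landau equation, where $s=1$, this condition reads $\gamma>-4$.

Rough data were considered in [GGL25, DGGL24, Ji24b], and the dissipation of the Fisher information was first exploited in [Ji24b]. Weighted Fisher informations were studied by Feng and Wang [FW25] and by Xu [Xu26]. We use Xu's device of comparing the weight with a collision-invariant weight on pairs.

All these regularity results concern exponents for which the Fisher information is subcritical. We know of no earlier large-data result for $\gamma\le-4$, and this is the new range in Theorem 1.2.

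### 1.3. Explanation of the critical exponent

This subsection is heuristic. A bump of mass $m$ and width $\lambda$ has Fisher information $I\approx m\lambda^{-2}$. It generates a diffusion coefficient of size $m\lambda^{-\sigma}\approx I\lambda^{2-\sigma}$.

If $\sigma<2$, the bound on $I$ makes a narrow bump too weak to resist the diffusion created by the rest of the gas. If $\sigma>2$, that is $\gamma<-4$, the bound allows the bump to dominate. Estimate (1.2) limits its Fisher information to $C\lambda^\eta$, which restores subcriticality for $\sigma<2+\eta$.

One should not expect (1.2) to come from a simple monotone functional. A smooth Lyapunov functional has to be critical at every Maxwellian under the constraints of mass, momentum and energy. The integral $\int f|\nabla\log f|^{2+\eta}$ is not.

### 1.4. Strategy of the proof

We maximize a localized Fisher information over all times, centres and scales. The supremum over centres and scales is modelled on the entropy of Colding and Minicozzi [CM12]. After rescaling, the maximum is a *core* with Fisher information close to one and with small mass. Its dissipation is small because the localizing weight varies slowly.

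The surrounding gas heats the core and dissipates its Fisher information. Small dissipation therefore forces the core to be isolated. We show that a core isolated in a ball of radius $R$ was already present a time $R^{5/2}$ earlier, and was then isolated in a ball of radius $16R$.

The errors in this step are negative powers of $R$. They absorb the small positive powers lost through supercriticality, and they are summable. The core can thus be followed back to $t=0$, where the right-hand side of (1.2) controls it.

We have no lower bound on $A[f]$ at the scale of the core. The coercivity and commutator estimates are therefore proved without any ellipticity assumption.

### 1.5. Organization of the paper

Section 2 collects elementary tools. Section 3 contains the coercivity estimates and Section 4 the commutator estimate. Theorem 1.4 is proved in Section 5 and Theorem 1.2 in Section 6. The local theory is in the appendix.

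## 2. Auxiliary tools

### 2.1. Two-particle notation

For $v\ne v_*$ set
$$
F=ff_*,\quad r=|v-v_*|,\quad n=\frac{v-v_*}{r},\quad y=\frac{v+v_*}2,\quad \Psi=r^{-\sigma},\quad p=\xi-\xi_*,
$$
$$
\theta=\frac{p\cdot n}{r},\qquad q=\frac{\Pi p}{r},\qquad B=\Pi(G-\theta\,\mathrm{Id}),\qquad B_*=\Pi(G_*-\theta\,\mathrm{Id}),\qquad \mathfrak d^2=|B|^2+|q|^2 .
$$
Exchanging $v$ and $v_*$ fixes $\theta$, reverses $n$ and $q$, and exchanges $B$ and $B_*$. We often use $|\Pi G-B|\lesssim|p|/r$. The localized dissipation is
$$
\mathcal D(w)=\iint w(v)\,F\Psi\,\mathfrak d^2,\qquad \mathcal D(E)=\mathcal D(\mathbf 1_E).
$$
Equation (1.1) reads $\partial_tf=\nabla\cdot(fJ)$ with $J=\int f_*\,j\,dv_*$ and $j=\Psi\,\Pi p$. A direct computation gives
$$
\partial_{v_i}j_k=\Psi\,(B_{ki}-n_kq_i-\sigma n_iq_k). \tag{2.1}
$$

### 2.2. Hardy inequalities

Let $\omega=\omega(\rho)>0$ be locally Lipschitz, bounded at infinity, and satisfy $\rho\omega'\ge-\frac34\omega$. Then $\operatorname{div}(\omega(|z|)z/|z|^2)\ge\omega/(4|z|^2)$. Integration by parts and Cauchy–Schwarz give
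$$
\int\frac{\omega(|v-x|)}{|v-x|^2}\,dm\le16\int\omega(|v-x|)\,d\mu . \tag{2.2}
$$
Define
$$
a(v)=\int\Psi f_*,\qquad \mathsf a_L(v)=\int_{r\le4L}\Psi f_*+L^{2-\sigma}\|f\|_{L^{d_*}(B(v,4L))},\qquad M_R=m\big(\langle\cdot/R\rangle^{-\sigma}\big).
$$
If $r\ge\rho$ and $\rho\le R$, then $\langle v_*/R\rangle\le2\langle v/R\rangle r/\rho$. Hence
$$
\int_{r\ge\rho}\Psi f_*\lesssim\rho^{-\sigma}\langle v/R\rangle^\sigma M_R\qquad(0<\rho\le R). \tag{2.3}
$$

**Lemma 2.1.** *Let $\sigma=2+\epsilon$ with $0\le\epsilon\le\eta^2$ and $0<\eta\le10^{-3}$. Assume that*
$$
\mu(B(x,\rho))\le2\rho^\eta\quad\text{for all }x,\rho. \tag{M}
$$
*Then, for $\rho>0$ and $L,R\ge1$, with constants independent of $\eta$ and $\epsilon$,*
$$
\int_{r\le\rho}\Psi f_*\lesssim\rho^{\eta-\epsilon},\qquad m(B(x,\rho))\lesssim\rho^{2+\eta},\qquad a(v)\lesssim(R+|v|)^\eta+R^{-\sigma}M_R, \tag{2.4}
$$
$$
\mathsf a_L(v)\lesssim R^\eta\big(\mu(B(v,8L))+L^{-2}m(B(v,8L))+R^{-1}\big),\qquad\mathsf a_L\lesssim L^\eta. \tag{2.5}
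$$

*Proof.* By (M) and the layer-cake formula, $\int_{r\le\rho}r^{-\epsilon}d\mu(v_*)\le4\rho^{\eta-\epsilon}$. Applying (2.2) with $\omega(r)=r^{-\epsilon}\min(1,\rho/r)^{1/2}$ gives the first bound in (2.4), and the second follows from it. For the third, split at $r=2(R+|v|)$; beyond this radius $R\langle v_*/R\rangle\lesssim r$.

For (2.5), apply (2.2) with $\omega=r^{-\epsilon}$, and Sobolev's inequality, to $\chi(r/4L)^2f_*$. This gives
$$\mathsf a_L(v)\lesssim\int_{r\le8L}r^{-\epsilon}d\mu(v_*)+\mu(B(v,8L))+L^{-2}m(B(v,8L)).$$
Split the integral at $\rho=R^{-1/\eta}$ and use $\rho^{-\epsilon}\le R^\eta$. The choice $R=1$ gives the last assertion. ∎

### 2.3. An algebraic lemma and an inequality on the sphere

We denote by $G^\circ$ the traceless part of $G$.

**Lemma 2.2.** *For every symmetric matrix $G$ there is a unit vector $e$ such that, for all unit vectors $n$ and all $\theta\in\mathbb R$,*
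$$|G^\circ|\,|e\wedge n|\lesssim|\Pi(n)(G-\theta\,\mathrm{Id})|.$$

*Proof.* Let $(e,\theta_0)$ minimize the right-hand side, with minimum $h$. Then $G=\theta_0\mathrm{Id}+t\,e\otimes e+E$ with $|E|\le\sqrt2h$. Put $s=|e\wedge n|$. Since $d\ge3$, every real $\beta$ satisfies
$$|\Pi(n)(e\otimes e-\beta\,\mathrm{Id})|^2\ge s^2(1-s^2)+\tfrac{d-2}{d-1}s^4\ge\tfrac12s^2.$$
Thus $|t|s\lesssim|\Pi(n)(G-\theta\,\mathrm{Id})|+h$. We conclude using $|G^\circ|\le|t|+\sqrt2h$ and the minimality of $h$. ∎

Choosing $e=e(v)$ measurably, we obtain $|G^\circ||e\wedge n|\lesssim|B|$.

**Theorem 2.3** ([Ji24a, Theorem 1.1], improving [GS25]). *If $U$ is smooth and even on $\mathbb S^{d-1}$, then*
$$
\int e^U\big(|\nabla^2U|^2+(d-2)|\nabla U|^2\big)\ge\Big(d+3-\frac1{d-1}\Big)\int e^U|\nabla U|^2 .
$$

For $d\ge3$ the constant is at least $11/2$.

## 3. Coercivity estimates

Since $\partial_t\log f=\operatorname{div}J+\xi\cdot J$, integration by parts gives $\frac d{dt}\mu(w)=\mathcal T(w,1)$. Here, for a weight $\omega=\omega(y,r)$,
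$$
\mathcal T(w,\omega)=-\iint F\Big\{2w\,G:\nabla_v(\omega j)+2\,\partial_kw\;\xi_i\,\partial_{v_i}(\omega j_k)+|\xi|^2\,\omega\, j\cdot\nabla w\Big\}. \tag{3.1}
$$
The first result is the computation of [GS25], carried out with a collision-invariant weight and keeping all the dissipation.

**Proposition 3.1.** *Let $\omega(y,r)\ge0$ be smooth for $r>0$, with $\omega$ and $r|\nabla\omega|$ bounded. Then*
$$
\mathcal T(1,\omega)\le-c\iint\omega F\Psi\,\mathfrak d^2+C\iint r|\nabla\omega|\,F\Psi\,\mathfrak d\,|q| .
$$
*In particular, $I(f)$ is non-increasing along admissible solutions.*

*Proof.* We call $\mathrm{Err}$ any quantity bounded by a multiple of the last integral. The derivative of $\omega$ in (3.1) contributes
$$-2\iint F\Psi\,r\,(B^Tq+\theta q)\cdot(\tfrac12\nabla_y\omega+n\,\partial_r\omega).$$
The part containing $\theta$ vanishes, because $q\cdot n=0$ and $\theta\,q\cdot\nabla_y\omega$ is odd under exchange. The rest is $\mathrm{Err}$.

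Put $S=B+B_*$ and $T=S\Pi$. By (2.1) and symmetrization,
$$
-\mathcal T(1,\omega)=\iint\omega F\Psi\big[|B|^2+|B_*|^2+\theta\operatorname{tr}T-(1+\sigma)\,q\cdot Sn\big]+\mathrm{Err}.
$$
In the coordinates $(y,r,n)$, the function $U=\log F$ is even in $n$, and
$$
\nabla_nU=\tfrac{r^2}2q,\quad\nabla_n^2U=\tfrac{r^2}4T,\quad\partial_rU=\tfrac r2\theta,\quad\nabla_n\theta=q+\tfrac12Sn,\quad\partial_r(rq)=\tfrac12Sn .
$$
An integration by parts on the sphere gives
$$\int F\theta\operatorname{tr}T\,dn=-\int F\big(\theta|rq|^2+2|q|^2+q\cdot Sn\big)dn.$$
In the first term write $F\theta=\frac2r\partial_rF$ and integrate by parts in $r$ against $\omega\,r^{d-1-\sigma}dr$. There is no boundary term since $\sigma<d$. We find
$$
\iint\omega F\Psi\,\theta\operatorname{tr}T=\iint\omega F\Psi\big[2(d-3-\sigma)|q|^2+q\cdot Sn\big]+\mathrm{Err}.
$$
Completing squares, we obtain
$$
-\mathcal T(1,\omega)=\iint\omega F\Psi\Big[\tfrac12|B-B_*|^2+\tfrac12|Sn-\sigma q|^2+\Gamma-\tfrac{\gamma^2}2|q|^2\Big]+\mathrm{Err},
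$$
where $\Gamma=\frac12|T|^2+2(d-2)|q|^2$. Theorem 2.3 says that $\int F\,\Gamma\,dn\ge11\int F|q|^2dn$, while $\gamma^2/2<9$. So $\frac2{11}\Gamma$ remains. Together with the two squares it controls $\mathfrak d^2$. ∎

Next we bound the traceless Hessian, with no assumption on the shape of $f$.

**Lemma 3.2.** *Let $\sigma\ge2$ and let $E$ be a ball of radius $\ell$. Then*
$$
\int_E|G^\circ|\,dm\lesssim\ell^{\sigma/2}\,\mathcal D(E)^{1/2}, \tag{3.2}
$$
$$
\ell^{-\sigma}m(E)\int_E|G^\circ|^2dm\lesssim\Big(\frac{\ell^2\|f\|_{L^{d_*}(E)}}{m(E)}\Big)^{3/2}\mathcal D(E). \tag{3.3}
$$

*Proof.* By Hölder's inequality, the part of $E$ within distance $\delta\ell$ of a line has mass at most $C\ell^2\delta^{4/3}\|f\|_{L^{d_*}(E)}$, for $\delta\le1$. Choose $\delta$ so that this equals $m(E)/2$. For each $v\in E$, at least half of the mass of $E$ then satisfies $|e(v)\wedge n|\ge\delta/2$. Lemma 2.2 gives (3.3).

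For (3.2), let $d\nu=\mathbf 1_E|G^\circ|\,dm$ and
$$V(v)=\int\Psi\,|e\wedge n|\,|e_*\wedge n|\,d\nu(v_*).$$
By Lemma 2.2, $\int V\,d\nu\lesssim\iint_{E\times E}F\Psi|B||B_*|\le\mathcal D(E)$.

Fix $s>0$ and let $\nu'$ be the restriction of $\nu$ to $\{V\le s\}$. Suppose that $\nu'\neq0$. Since $\nu'$ has a bounded density,
$$\Theta=\sup_{x,\ \rho\le\ell}\rho^{-3/2}\nu'(B(x,\rho))$$
is finite. Pick a ball $E'$ of radius $\rho\le\ell$ with $\nu'(E')\ge\Theta\rho^{3/2}/2$.

The part of $E'$ within distance $\delta\rho$ of a line is covered by $C/\delta$ balls of radius $2\delta\rho$. Its $\nu'$-measure is thus at most $C\delta^{1/2}\nu'(E')$, which is at most $\nu'(E')/4$ for a small absolute $\delta$. Consequently $|e\wedge n|$ and $|e_*\wedge n|$ are both at least $\delta/2$ on half of $E'\times E'$, measured with $\nu'\otimes\nu'$. It follows that $s\,\nu'(E')\gtrsim\rho^{-\sigma}\nu'(E')^2$, and therefore
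$$s\gtrsim\Theta\rho^{3/2-\sigma}\ge\ell^{-\sigma}\nu\{V\le s\}.$$
Taking $s=c\,\ell^{-\sigma}\nu(E)$ with $c$ small, we get $\nu\{V>s\}\ge\nu(E)/2$. Hence $\int V\,d\nu\gtrsim\ell^{-\sigma}\nu(E)^2$. ∎

The last estimate of this section expresses that mass in one region dissipates the Fisher information of another.

**Lemma 3.3.** *Let $\sigma\ge2$ and $E=B(x,2\ell)$. Let $\zeta\ge0$ be Lipschitz, vanish on $B(x,3\ell)$, and satisfy $\zeta\lesssim|\cdot-x|^{-\sigma}$. Then*
$$
m(\zeta)\,\mu(B(x,\ell))\lesssim m(\zeta)\,\ell^{\sigma/2}\mathcal D(E)^{1/2}+\big(m(E)\,m(\zeta)\,\mathcal D(E)\big)^{1/2}+\ell^{-2}m(E)\,m(\zeta+\ell|\nabla\zeta|).
$$

*Proof.* Let $\phi=\chi(|v-x|/\ell)$. Integrate the identity
$$-\tfrac{d-1}d\operatorname{tr}G=-G^\circ n\cdot n-\operatorname{tr}B-(d-1)\theta$$
against $\phi\,\zeta_*F$. On the left we use $-\int\phi\operatorname{tr}G\,dm=\mu(\phi)-m(\Delta\phi)$.

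On the right, the first term is bounded by (3.2). The second is bounded by Cauchy–Schwarz, since $\phi\zeta_*\lesssim\mathbf 1_E\Psi$. In the third we write $F\theta=r^{-1}n\cdot(\nabla_v-\nabla_{v_*})F$ and integrate by parts, using $r\ge\ell$. ∎

## 4. Commutator estimate

We now estimate the cost of localizing the Fisher information.

**Proposition 4.1.** *Let $2\le\sigma\le2.1$ and $0<L\le\Lambda$. Let $w\ge0$ be smooth and bounded together with its derivatives, and set*
$$g(v)=\sup_{B(v,4L)}\big(|\nabla w|+L|\nabla^2w|\big).$$
*Then admissible solutions satisfy*
$$
\frac d{dt}\mu(w)+c\,\mathcal D(w)\le C\Lambda\,\mathcal D(g)+\frac C\Lambda\,\mu(g\,\mathsf a_L)+\mathcal R_1+C\mathcal R_2, \tag{4.1}
$$
*where*
$$
\mathcal R_1=\iint\big(1-\chi(\tfrac rL)\big)F\Psi\,(\Pi:\nabla^2w)\,|\xi|^2,\qquad
\mathcal R_2=\iint_{r\ge L}F\Psi\Big(\frac w{r^2}+\frac{|\nabla w|}r\Big)\big(|\xi|^2+|\xi_*|^2\big).
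$$

*Proof.* Put $\omega^\infty=1-\chi(r/L)$. For each $\rho=2^{-i}L$, $i\ge0$, multiply $\chi(r/\rho)-\chi(2r/\rho)$ by a smooth partition of unity in $y$, subordinate to a lattice of balls of radius $\rho$. This gives $\chi(r/L)=\sum_\alpha\omega_\alpha(y,r)$ with $\omega_\alpha\ge0$ and $|\nabla\omega_\alpha|\lesssim1/\rho$. Each $\omega_\alpha$ is supported in
$$\Omega_\alpha=\{\rho/2\le r\le2\rho\}\cap(E_\alpha\times E_\alpha),\qquad E_\alpha=B(y_\alpha,2\rho).$$
The sets $\Omega_\alpha$ have bounded overlap. So do the balls $E_\alpha$ of any fixed radius. With $\bar\omega=\sum_\alpha w(y_\alpha)\omega_\alpha$ and $\phi_\alpha=w-w(y_\alpha)$,
$$
\mathcal T(w,1)=\mathcal T(w,\omega^\infty)+\mathcal T(1,\bar\omega)+\sum_\alpha\mathcal T(\phi_\alpha,\omega_\alpha).
$$

**Step 1: the first two terms.** By (2.1), $\partial_{v_i}(\omega^\infty j_k)$ equals $\omega^\infty\Psi(\Pi G)_{ki}$ plus a matrix of size $\Psi|p|r^{-1}\mathbf 1_{r\ge L}$. The $n\otimes n$ component of this matrix vanishes, so its contraction with $G$ involves only $\Pi G$.

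In the third term of (3.1) we write $Fj=\Psi\Pi(\nabla_v-\nabla_{v_*})F$ and integrate by parts. This produces $\mathcal R_1$, a term bounded by $C\mathcal R_2$, and $2\iint F\omega^\infty\Psi\,\nabla w\cdot\Pi G\xi$. The last one cancels the leading part of the second term of (3.1). Hence
$$
\mathcal T(w,\omega^\infty)\le-\iint w\,\omega^\infty F\Psi\,\mathfrak d^2+C\iint_{r\ge L}wF\Psi\,\mathfrak d\,\frac{|p|}r+\mathcal R_1+C\mathcal R_2 .
$$
Furthermore,
$$|\bar\omega-w\chi(r/L)|\lesssim Lg,\qquad r|\nabla\bar\omega|\lesssim Lg+w\mathbf 1_{r\ge L}.$$
Proposition 3.1, the bound $|q|\le|p|/r$ and Young's inequality give
$$
\mathcal T(w,\omega^\infty)+\mathcal T(1,\bar\omega)\le-c\,\mathcal D(w)+CL\,\mathcal D(g)+\mathcal R_1+C\mathcal R_2 .
$$

**Step 2: one dyadic piece.** We drop the index $\alpha$ from $E$, $\phi$, $\omega$ and $\Omega$. Put $g_\alpha=\inf_Eg$ and
$$
X=\iint_\Omega F\Psi\,\mathfrak d^2,\qquad Y=\rho^{-\sigma-2}m(E)\mu(E),\qquad Z=\rho^{-\sigma}m(E)\int_E|G^\circ|^2dm .
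$$
On $\Omega$ we have $|\phi|+\rho|\nabla\phi|+\rho^2|\nabla^2\phi|\lesssim\rho g_\alpha$. By (2.1),
$$\rho^{-1}|j|+|\nabla_v(\omega j)|\lesssim\Psi\mathfrak d,\qquad|G:\nabla_v(\omega j)|\lesssim\Psi\,|\Pi G|\,\mathfrak d.$$
The first two terms of (3.1) are therefore $O\big(\rho g_\alpha(X+\sqrt{XY})\big)$.

We estimate the third term in two ways. Integrating by parts as in Step 1 bounds it by $C\rho g_\alpha(Y+\sqrt{XY})$. Alternatively, since $f|\xi|^2=\xi\cdot\nabla f$, it equals
$$
\iint F\big[\operatorname{tr}G\;\omega\,j\cdot\nabla\phi+\xi\cdot\nabla_v(\omega\,j\cdot\nabla\phi)\big].
$$
As $|\operatorname{tr}G|\lesssim|G^\circ|+|\Pi G|$, this is $O\big(\rho g_\alpha(X+\sqrt{XY}+\sqrt{XZ})\big)$.

Let $s=\|f\|_{L^{d_*}(E)}$. By (3.3), $\sqrt{XZ}\lesssim(\rho^2s/m(E))^{3/4}\mathcal D(E)$. Using $\min(Y,\sqrt{XZ})\le Y^{3/7}(\sqrt{XZ})^{4/7}$, in which the mass cancels, we get
$$
|\mathcal T(\phi,\omega)|\lesssim\rho g_\alpha\Big(X+\sqrt{XY}+\big(\rho^{-\sigma}s\,\mu(E)\big)^{3/7}\mathcal D(E)^{4/7}\Big).
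$$

**Step 3: summation.** We have $\rho(X+\sqrt{XY})\lesssim\Lambda X+\Lambda^{-1}\rho^2Y$, and
$$\sum_\alpha g_\alpha X\lesssim\mathcal D(g),\qquad\sum_\alpha g_\alpha\rho^2Y\lesssim\int g\Big(\int_{r\le4L}\Psi f_*\Big)d\mu.$$
Since $1-3\sigma/7\ge1/10$ and $\Lambda\ge L$, Young's inequality bounds the remaining term by
$$
C(\rho/L)^{1/10}\,g_\alpha\big(\Lambda\,\mathcal D(E)+\Lambda^{-1}L^{2-\sigma}s\,\mu(E)\big).
$$
We sum first over the balls of a given radius and then over $\rho$. This proves (4.1). ∎

## 5. Proof of the Morrey estimate

In this section $\sigma=2+\epsilon$ with $0\le\epsilon\le\eta^2$ and $\eta\le10^{-3}$. We stress that the constants do not depend on $\eta$ or $\epsilon$.

### 5.1. Backward persistence of a core

We say that $f$ has an *$(R,\alpha,M)$-core at time $t$* if
$$
\mu_t(B_R)\ge\alpha,\qquad m_t(B_{4R})\le M,\qquad\mathcal D_t(B_{2R})\le R^{-12/5}.
$$

**Proposition 5.1.** *There is $R_*=R_*(d)$ with the following property. Let $f$ be admissible and satisfy (M) at every time of $[0,t_0]$. Suppose that $f$ has an $(R,\alpha,M)$-core at time $t_0$, with $R\ge R_*$, $\alpha\ge\frac14$ and $M\le2$. Put $\tau=R^{5/2}$. Then*
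$$
\mu_t(B_{16R})\ge\alpha':=\alpha-CR^{-1/50},\qquad m_t(B_{64R})\le M':=M+CR^{-1/10} \tag{5.1}
$$
*for all $t\in\mathcal I:=[\max(0,t_0-\tau),t_0]$. If $t_0>\tau$, then $f$ has a $(16R,\alpha',M')$-core at some time in $[t_0-\tau,t_0-\tau/2]$.*

*Proof.* Let $m_0=m_{t_0}(B_{4R})\in(0,2]$.

**Step 1: the core is isolated at time $t_0$.** Use Lemma 3.3 with $x=0$ and $\ell=R$. Take for $\zeta$ the product of $|v|^{-\sigma}$ with a cutoff equal to $0$ on $B_{3R}$ and to $1$ outside $B_{4R}$. With $\delta=m_{t_0}(\zeta)$ we get
$$
\delta\lesssim\delta R^{\sigma/2-6/5}+(m_0\delta)^{1/2}R^{-6/5}+R^{-2}m_0(\delta+R^{-\sigma}m_0).
$$
For large $R$ this gives $\delta\lesssim m_0R^{-12/5}$, that is,
$$
\int_{|v|>4R}|v/R|^{-\sigma}\,dm_{t_0}\lesssim m_0R^{-3/10}. \tag{5.2}
$$
In particular $c\,m_0\le M_R(t_0)\le2m_0$. Let $\mathcal I'\subset\mathcal I$ be the largest interval ending at $t_0$ on which $M_R\le4m_0$. By (2.4), on $\mathcal I'$ we have
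$$
a(v)\lesssim(R+|v|)^\eta. \tag{5.3}
$$

**Step 2: the total dissipation.** Apply (4.1) with $w_1=\langle v/R^2\rangle^{-1/2}$ and $L=\Lambda=\vartheta R^2$. Here $g\lesssim R^{-2}w_1$. A small $\vartheta=\vartheta(d)$ thus allows us to absorb $C\Lambda\mathcal D(g)$.

For $r\ge L$ we have $w_1(v)\lesssim rR^{-2}w_1(v_*)$. Hence
$$w_1r^{-2}+|\nabla w_1|r^{-1}\lesssim R^{-4}\min\big(w_1(v),w_1(v_*)\big).$$
By (2.5), (5.3) and (M), the other terms on the right of (4.1) are at most
$$CR^{-4}\mu\big(w_1(R^2+|v|)^\eta\big)\lesssim R^{-4+4\eta}.$$
Also $\mu(w_1)\lesssim R^{2\eta}$ by (M). Setting $\mathcal E(t)=\mathcal D_t(w_1)+R^{-5/2}$, we conclude that
$$
\int_{\mathcal I'}\mathcal E\,dt\lesssim R^{2\eta}. \tag{5.4}
$$

**Step 3: the mass does not move.** Let $\psi=R^{-2}\langle v/R\rangle^{-\sigma-2}$. Consider a bounded $\varphi$ with $|\nabla^2\varphi|\lesssim\psi$ and $|\nabla\varphi|\lesssim(R+|v|)\psi$. Then $|\nabla\varphi-\nabla\varphi_*|\lesssim r(\psi+\psi_*)$. In the identity
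$$\frac d{dt}m(\varphi)=-\frac12\iint F\,j\cdot(\nabla\varphi-\nabla\varphi_*)$$
we insert the cutoffs $\chi(r/\rho)$ and $1-\chi(r/\rho)$, with $\rho=R^{5/8}$.

By Cauchy–Schwarz, the first part is at most
$$
C\iint_{r\le2\rho}F\Psi r^2|q|\psi\lesssim\mathcal E^{1/2}\Big(\iint_{r\le2\rho}Fr^{4-\sigma}\frac{\psi^2}{w_1}\Big)^{1/2}\lesssim R^{-2}\rho\,M_R\,\mathcal E^{1/2}.
$$
In the second part we integrate by parts, which bounds it by $C\int\psi\big(\int_{r\ge\rho}\Psi f_*\big)dm$. The geometric mean of (2.3) and (5.3) gives
$$\int_{r\ge\rho}\Psi f_*\lesssim\rho^{-1}R^\eta\langle v/R\rangle^2.$$
So the second part is $O(R^{-2+\eta}\rho^{-1}M_R)$. Integrating in time and using (5.4), we find for $t\in\mathcal I'$
$$
|m_t(\varphi)-m_{t_0}(\varphi)|\lesssim m_0R^{-2+\eta}\big(\rho\,\tau^{1/2}+\tau\rho^{-1}\big)\lesssim m_0R^{-1/10}.
$$
The choice $\varphi=\langle v/R\rangle^{-\sigma}$ gives $M_R\le3m_0$ on $\mathcal I'$. By continuity, $\mathcal I'=\mathcal I$.

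Next take for $\varphi$ a cutoff between $B_{4R}$ and $B_{5R}$, and then one between $B_{64R}$ and $B_{65R}$. Together with (5.2), this yields for $t\in\mathcal I$
$$
m_0(1-CR^{-1/10})\le m_t(B_{5R})\le m_t(B_{64R})\le m_0(1+CR^{-1/10}). \tag{5.5}
$$
This proves the second bound in (5.1).

**Step 4: an annulus around the core carries little Fisher information.** Let $\mathcal A=\{8R\le|v|\le11R\}$, $x\in\mathcal A$ and $\ell\le R/2$. By (5.5), $m(B(x,2\ell))\lesssim m_0R^{-1/10}$.

Use Lemma 3.3 with $\zeta$ equal to $R^{-\sigma}$ times a cutoff between $B_{5R}$ and $B_{6R}$. By (5.5), both $m(\zeta)$ and $m(\zeta+\ell|\nabla\zeta|)$ are comparable to $R^{-\sigma}m_0$. Therefore
$$
\mu(B(x,\ell))\lesssim\big(\ell^{\sigma/2}+R^{\sigma/2-1/20}\big)\mathcal E^{1/2}+\ell^{-2}.
$$
Put $L=R^{19/20}$. Take first $\ell=R/2$, and then $\ell=8L$ combined with (2.5). Since $\mathcal E^{1/2}\ge R^{-5/4}$, we obtain
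$$
\mu(\mathcal A)\lesssim R^{1+\eta}\mathcal E^{1/2},\qquad\sup_{\mathcal A}\mathsf a_L\lesssim R^{19/20+2\eta}\mathcal E^{1/2}. \tag{5.6}
$$

**Step 5: Fisher information does not enter the core.** Apply (4.1) with a cutoff $w_2$ between $B_{9R}$ and $B_{10R}$, with $L=R^{19/20}$ and $\Lambda=R^{39/40}$. Then $g\lesssim R^{-1}\mathbf 1_{\mathcal A}$, and (5.6) gives
$$
\Lambda\,\mathcal D(g)+\Lambda^{-1}\mu(g\,\mathsf a_L)\lesssim R^{-1/40+3\eta}\,\mathcal E .
$$
For $|v|\le10R$, (2.3) gives $\int_{r\ge L}\Psi f_*\lesssim L^{-2}$, and (M) gives $\int_{r\ge L}\Psi\,d\mu(v_*)\lesssim L^{-2+\eta}$. Moreover $\mu(B_{10R})\lesssim R^\eta$ and $m(B_{10R})\lesssim1$. Thus
$$|\mathcal R_1|+\mathcal R_2\lesssim L^{-4}R^\eta\le R^{-1}\mathcal E.$$
By (5.4), every $t\in\mathcal I$ satisfies
$$\mu_{t_0}(w_2)\le\mu_t(w_2)+CR^{-1/40+5\eta}.$$
Since $5\eta\le1/200$, this is the first bound in (5.1).

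Finally, suppose that $t_0>\tau$. By (5.4) there is $t\in[t_0-\tau,t_0-\tau/2]$ with $\mathcal D_t(B_{32R})\lesssim R^{2\eta-5/2}$. For large $R$ this is less than $(16R)^{-12/5}$. ∎

Fix $R_0=R_0(d)\ge R_*$ so large that the errors in (5.1), summed over $R=16^iR_0$, $i\ge0$, are less than $1/4$. Each application of Proposition 5.1 either reaches $t=0$ or goes back in time by at least $R_0^{5/2}/2$. Finitely many applications therefore give the following statement.

**Corollary 5.2.** *If (M) holds on $[0,t_0]$ and $f$ has an $(R_0,\frac12,1)$-core at time $t_0$, then there is a ball $E$ such that, at time $t=0$, $\mu(E)\ge\frac14$ and $m(E)\le2$.*

### 5.2. The maximum is a core

*Proof of Theorem 1.4.* Let $\kappa=\sqrt\eta$ and $w=\langle v\rangle^{-\kappa}$. Define
$$
\mathcal N=\sup_{0\le t\le T,\ x\in\mathbb R^d,\ \lambda>0}\ \lambda^{-\eta}\int w\Big(\frac{v-x}\lambda\Big)\,d\mu_t .
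$$
The left-hand side of (1.2) is at most $2\mathcal N$. The measures $\mu_t$ have bounded, rapidly enough decaying densities, and $0<\eta<\kappa<d$. So the expression under the supremum tends to zero as $\lambda\to0$, as $\lambda\to\infty$, and as $|x|\to\infty$. The supremum is therefore attained, at a time $t_0$.

Equation (1.1) is invariant under $f\mapsto\beta f(\beta\lambda^{\gamma+d}t,x+\lambda v)$. Both $\mathcal N$ and $\int f_0|\nabla\log f_0|^{2+\eta}$ are multiplied by $\beta\lambda^{2+\eta-d}$ under this map. We may thus assume that $\mathcal N=1$ and that the maximum is at $x=0$, $\lambda=1$. Then (M) holds on $[0,T]$ and $\mu_{t_0}(w)=1$.

Differentiating in $\lambda$ at the maximum gives
$$\int w\,\frac{|v|^2}{1+|v|^2}\,d\mu_{t_0}=\frac\eta\kappa=\kappa.$$
Use this identity directly, and also in (2.2) with $\omega=w|v|^2/(1+|v|^2)$. We get
$$
\mu_{t_0}(B_1)\ge1-2\kappa,\qquad m_{t_0}(B_{4R_0})\lesssim R_0^3\,\kappa. \tag{5.7}
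$$

Suppose that $t_0>0$, so that $\frac d{dt}\mu(w)\ge0$ at $t_0$. Apply (4.1) at this time with $L=\Lambda=\kappa^{-1/4}$. Then $g\lesssim\kappa Lw$ and $L^\eta\lesssim1$. By (2.5),
$$\Lambda\,\mathcal D(g)\lesssim\kappa^{1/2}\mathcal D(w),\qquad\Lambda^{-1}\mu(g\,\mathsf a_L)\lesssim\kappa.$$
For $r\ge1$ we have $w(v)\lesssim r^\kappa w(v_*)$. Hence (2.4) gives
$$\mathcal R_2\lesssim\mu(w)\sup_v\int_{r\ge L}r^{\kappa-1-\sigma}f_*\lesssim L^{-1/2}.$$

In $\mathcal R_1$ the contribution of distant particles has no a priori bound, but it has a favourable sign. Indeed, since $d\ge3$,
$$
\Pi:\nabla^2w\le\kappa w\big(-2\langle v\rangle^{-4}+\kappa\langle v\rangle^{-2}\big).
$$
Let $a^\infty(v)=\int(1-\chi(r/L))\Psi f_*$, and recall that $M_1=m(\langle\cdot\rangle^{-\sigma})$. By (2.4), $a^\infty\lesssim M_1+\langle v\rangle^\eta$ everywhere. On $B_1$ we have $r\le2\langle v_*\rangle$, so (2.4) also gives $a^\infty\ge cM_1-C$ there. With (5.7) we obtain, for small $\kappa$,
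$$\mathcal R_1\le-c\kappa M_1+C\kappa+C\kappa^2(M_1+1)\le C\kappa.$$
Altogether,
$$
\mathcal D_{t_0}(w)\lesssim\kappa^{1/8}. \tag{5.8}
$$

Now fix $\eta=\eta(d)$ so small that (5.7) and (5.8) make $f$ have an $(R_0,\frac12,1)$-core at time $t_0$. By Corollary 5.2, there is a ball $E$ with $\mu(E)\ge\frac14$ and $m(E)\le2$ at time $0$. If $t_0=0$, the same conclusion follows directly from (5.7). In both cases Hölder's inequality gives
$$
\frac14\le2^{\eta/(2+\eta)}\Big(\int f_0|\nabla\log f_0|^{2+\eta}\Big)^{2/(2+\eta)}.
$$
Since $\mathcal N=1$, this proves (1.2). ∎

## 6. Proof of global existence

*Proof of Theorem 1.2.* Take $\varepsilon_d=\eta^2$. We may assume that $f_0\ne0$. Fix a large $k\ge10d$ and put
$$f_0^\delta=f_0+\delta\langle v\rangle^{-k-d},\qquad0<\delta\le1.$$
By Lemma A.2, this datum launches an admissible solution $f=f^\delta$ on a maximal time interval. We estimate it on the intersection of that interval with $[0,T]$. Constants may now depend on $f_0,\gamma,k$ and $T$, but not on $\delta$.

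**Step 1: the data.** We use two classical facts about a smooth function $h\ge0$. The first is $|\nabla h|^2\le2\|\nabla^2h\|_\infty h$. The second is
$$\int_0^1|(h^{1/3})'|\lesssim\|h\|_{C^3([0,1])}^{1/3}$$
in one variable [CJS83, Lemma 1]. Write
$$\frac{|\nabla h|^{2+\eta}}{h^{1+\eta}}=3\Big(\frac{|\nabla h|^2}{h}\Big)^{(1+\eta)/2}h^{1/6-\eta/2}\,|\nabla h^{1/3}|,$$
and apply the second fact along the coordinate lines of each unit cube. Since $k>3d$, the sum over the cubes converges. So $\int f_0^\delta|\nabla\log f_0^\delta|^{2+\eta}\le C$, and hence $I(f_0^\delta)\le C$.

**Step 2: subcritical bounds.** By Proposition 3.1, $I(f(t))\le C$. Hence $\|f\|_{L^{d_*}}\le C$, and Lemma A.1 gives $A[f]\ge c\langle v\rangle^\gamma\mathrm{Id}$. We claim that
$$m(B(x,\rho))\le C\rho^\nu\qquad\text{for some }\nu>\max(\sigma,2\sigma-2).$$
If $\sigma<2$, this holds with $\nu=2$ by (2.2). If $\sigma\ge2$, it holds with $\nu=2+\eta$ by Theorem 1.4 and (2.4).

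In particular $\|a\|_\infty\le C$. For $\varphi=\langle v\rangle^{k-d}$, the weak form of (1.1) gives
$$\frac d{dt}m(\varphi)\le C\iint F\Psi(\varphi+\varphi_*)\le Cm(\varphi).$$
Thus $m(\varphi)\le C$, and $m(B(v,\rho))\le C\min(\rho^\nu,\langle v\rangle^{d-k})$ for $\rho\le2$. If $k$ is large, interpolation between these two bounds shows that
$$
\beta(\rho):=\sup_{t,v}\ \langle v\rangle^{-2\gamma}\int_{r\le2\rho}r^{2-2\sigma}f_*\longrightarrow0\quad\text{as }\rho\to0,\text{ uniformly in }\delta.
$$

**Step 3: Lebesgue bounds.** With $u=f^{7/2}$,
$$
\frac d{dt}\int u^2=-\frac{24}7\int A[f]\nabla u\cdot\nabla u+12\int u\,b[f]\cdot\nabla u .
$$
Split $K=K^0+K^\infty$ with $K^0=\chi(|z|/\rho)K$, and split $b[f]=b^0+b^\infty$ accordingly. The divergence of $b^\infty$ is bounded by $C_\rho$, so $b^\infty$ contributes at most $C_\rho\int u^2$.

Since $|b^0|\le C\int_{r\le2\rho}\Psi|\nabla f_*|$, Cauchy–Schwarz gives
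$$|b^0|^2\le C\beta(\rho)\langle v\rangle^{2\gamma}\int r^{-2}d\mu(v_*).$$
By Hardy's inequality,
$$
\int\langle v\rangle^{-\gamma}|b^0|^2u^2\le C\beta(\rho)\,I(f)\int\big|\nabla(\langle v\rangle^{\gamma/2}u)\big|^2 .
$$
For small $\rho$ the diffusion absorbs the contribution of $b^0$. Gronwall's lemma gives $\|f\|_{L^7}\le C$. Consequently, for large $k$,
$$\int\langle v\rangle^{-4\gamma}f^4\le\Big(\int f^7\Big)^{1/2}\Big(\int\langle v\rangle^{-8\gamma}f\Big)^{1/2}\le C.$$

**Step 4: conclusion.** By Lemma A.2, $f^\delta$ exists on $[0,T]$ and is bounded in every $H^l_k$, uniformly in $\delta$. By the equation, so is $\partial_tf^\delta$. A subsequence converges, as $\delta\to0$, to a non-negative solution in $C^1([0,T];H^\infty_k)$ with datum $f_0$. By the uniqueness in Lemma A.2, this solution depends neither on $k$ nor on $T$. ∎

## Appendix A. Local theory

The arguments here are standard. We include them because the usual references assume $\gamma\ge-d$.

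**Lemma A.1.** *Suppose that $f\ge0$ has mass bounded above and below by positive constants, and that its energy and its $L^p$ norm are bounded for some $p>1$. Then there are $c,\delta>0$, depending only on these bounds and on $d,p$, such that*
$$(\mathbf 1_{|z|\ge\delta}K)*f\ge c\langle v\rangle^\gamma\,\mathrm{Id}.$$

*Proof.* Half of the mass lies in a fixed ball $B_R$. By Hölder's inequality, for small $\delta$ at most a quarter of the mass lies in $B_R$ within distance $\delta$ of any given line. Take the line $v+\mathbb Re$, with $|e|=1$. On the rest of $B_R$,
$$K(z)e\cdot e=|z|^\gamma|z\wedge e|^2\ge\delta^2(R+|v|)^\gamma.\qquad∎$$

**Lemma A.2.** *Assume (A). Let $k\ge10d$ and let $f_0\in H_k^\infty$ be non-negative and non-zero. Then (1.1) has a unique maximal non-negative solution $f\in C^1([0,T^*);H^\infty_k)$ with datum $f_0$. It has the following properties.*

1. *If $\|\langle v\rangle^{-\gamma}f\|_{L^4}\le P$ on $[0,T)$, with $T\le T^*$ finite, then $T<T^*$ and $\|f(t)\|_{H^l_k}\le e^{Ct}\|f_0\|_{H^l_k}$ on $[0,T]$. The constant depends only on $d,\gamma,l,k,P$ and on the bounds for mass and energy in Lemma A.1.*
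2. *If $f_0\ge c_0\langle v\rangle^{-k-d}$ with $c_0>0$, then $f$ is admissible on compact subintervals.*

*Proof.* **The energy estimate.** Split $K=K^0+K^\infty$ at a small scale $\rho$, as in Section 6. Test the derivative $\partial^\alpha$ of the equation, $|\alpha|\le l$, with $\langle v\rangle^{2k}\partial^\alpha f$.

All derivatives of $K^\infty*f$ are bounded by $C_\rho$. Apart from the diffusion, the terms generated by $K^\infty$ with $|\alpha|+1$ derivatives on $f$ are exact derivatives up to lower order. This uses, for symmetric $S$,
$$\partial_sh\,S_{ij}\partial_{ij}h=S_{ij}\big[\partial_i(\partial_sh\,\partial_jh)-\tfrac12\partial_s(\partial_ih\,\partial_jh)\big].$$
By Lemma A.1, the total contribution of $K^\infty$ is at most
$$-c\|f\|^2_{H^{l+1}_{k+\gamma/2}}+C_\rho\|f\|_{H^l_k}^2,$$
with $c$ independent of $\rho$.

After one integration by parts, $K^0$ produces products $(K^0*\nabla^if)\nabla^{i'}f$ with $i+i'\le l+1$. The Hölder, Young and Gagliardo–Nirenberg inequalities give
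$$
\|(K^0*\nabla^if)\nabla^{i'}f\|_{L^2(B(x,1))}\le C\|K^0\|_{L^{4/3}}\|f\|_{L^4(B(x,3))}\|f\|_{H^{l+1}(B(x,3))}.
$$
Summing over a covering by unit balls, $K^0$ contributes at most
$$CP\|K^0\|_{L^{4/3}}\|f\|^2_{H^{l+1}_{k+\gamma/2}}.$$
Since $4\sigma/3<d$, this is absorbed for small $\rho$. The exponential bound in (1) follows.

**Existence.** Replace $K$ by $(1-\chi(N|z|))K$. All derivatives of the coefficients are then bounded in terms of the mass. Picard iteration on the linear equations is a contraction in $H^0_k$ for short times. It yields a global non-negative solution in $H_k^\infty$ that conserves mass and energy.

The energy estimate holds uniformly for large $N$, and $\|\langle v\rangle^{-\gamma}f\|_{L^4}\le C\|f\|_{H^d_k}$. A continuity argument gives bounds in every $H^l_k$ on a time interval that depends only on the mass and on $\|f_0\|_{H^d_k}$. Letting $N\to\infty$ gives local existence, and also the continuation statement in (1).

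**Uniqueness.** The difference $h=f-\tilde f$ of two solutions satisfies
$$\partial_th=\nabla\cdot\big(A[f]\nabla h-b[f]h+A[h]\nabla\tilde f-b[h]\tilde f\big).$$
We have $\|K^\infty*h\|_{W^{1,\infty}}\le C_\rho\|h\|_{L^1}\le C_\rho\|h\|_{H^0_d}$. Testing with $\langle v\rangle^{2d}h$ gives
$$
\frac d{dt}\|h\|_{H^0_d}^2+\big(c-C\|K^0\|_{L^1}\big)\|\nabla h\|^2_{H^0_{d+\gamma/2}}\le C_\rho\|h\|_{H^0_d}^2 .
$$
Choosing $\rho$ small and applying Gronwall's lemma, we get $h=0$.

**The lower bound.** On compact time intervals $A[f]$ and $\operatorname{div}b[f]$ are bounded. For large $C$, the function $c_0e^{-Ct}\langle v\rangle^{-k-d}$ is then a subsolution of the non-divergence form of the equation. The maximum principle gives (2). ∎
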